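\documentclass[twoside,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ip}[2]{{\langle {#1} , {#2} \rangle}}
\newcommand{\M}{\mathbb M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{\textsc{$p$-Operator Spaces and $L_p$ Fourier Multipliers}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an infinite locally compact abelian group, and let $1<p<\infty$
with $p\not=2$.  We show that the commutative algebra $PM_p(G)$ of $L_p$ Fourier
multipliers contains every matrix algebra $\mc B(\ell_p^n)$ as an almost
isometric, almost contractively complemented $p$-operator subspace.  We use
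this to determine the Banach spaces $X$ for which every scalar multiplier is
bounded on $L_p(G,X)$: up to isomorphism, they are exactly the subspaces of
quotients of $L_p$ spaces.  We also show that $PM_p(G)$ is isomorphic, as a
Banach space, to $\mc B(\ell_p)$ when $G$ is second countable.  Finally, we show
that Nehari's theorem fails on $\ell_p$, which answers a question of
B\"ottcher and Silbermann.
\end{abstract}

\section{Introduction}

Let $G$ be a locally compact abelian group, and let $1<p<\infty$.  An
\emph{$L_p$ Fourier multiplier} is a bounded operator on $L_p(G)$ which commutes
with translations.  The multipliers form a commutative Banach algebra
$PM_p(G)$, the dual of the Fig\`a-Talamanca-Herz algebra $A_p(G)$.  Plancherel's
theorem identifies $PM_2(G)$ with $L_\infty(\hat G)$, but no such description is
available for other $p$.  A basic problem of vector-valued harmonic analysis is
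to find the Banach spaces $X$ for which
\[ T\otimes I_X \text{ is bounded on } L_p(G,X) \qquad (T\in PM_p(G)). \]

In \cite{Herz}, with convolution operators in view, Herz studied the spaces to
which \emph{all} operators on $L_p$ extend.  Kwapie\'n identified these in
\cite{Kw} as the subspaces of quotients of $L_p$ spaces, or $SQ_p$ spaces.
So it is sufficient that $X$ be isomorphic to an $SQ_p$ space, and the question
is whether the multipliers alone make this necessary.  When $p=2$ and $G$ is
infinite, they do: this follows from work of Defant and Junge \cite{DJ} for
compact groups, and is due to Arhancet \cite{Arh} in general.  Those arguments
use the fact that every bounded function on $\hat G$ defines a multiplier.
For $p\not=2$, Pisier showed in \cite[Proposition~8.1.3]{Pis2} that on an
infinite compact group some multiplier does not extend to the Schatten class
$S_p$, and Arhancet extended this to all infinite $G$ in \cite{Arh}.  Such results
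exclude particular spaces.  To our knowledge, the general question has remained
open for every $p\not=2$.

In \cite{Daws}, building on Pisier \cite{Pis1} and Le Merdy \cite{LM}, Daws
treated $PM_p(G)$ as a \emph{$p$-operator space}.  That is, one keeps track of the
norms of all matrices of multipliers, acting on $\ell_p^n(L_p(G))$.
This is the idea which we shall use.  For $p=2$ and $G$ abelian the matrix norms
carry no new information, as $L_\infty(\hat G)$ is a minimal operator space.
We find the opposite behaviour for $p\not=2$: the multipliers contain a
complemented copy of each $\mc B(\ell_p^n)$, with all of its matrix norms
(Theorem~\ref{main}).  The copy is a subspace, and of course not a subalgebra.
It is obtained by building a $p$-operator row space and a $p$-operator column
space out of multipliers, and then multiplying them together.

In this paper, we prove this embedding theorem and draw three consequences, for
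$p\not=2$ and $G$ infinite.  The first is the solution of the problem above, with
the exact constant (Theorem~\ref{vector}).  The second is that, for second
countable $G$, the Banach space $PM_p(G)$ is isomorphic to $\mc B(\ell_p)$, and so
fails the approximation property (Theorem~\ref{iso}).  The third concerns
Nehari's theorem \cite{Neh}, that every bounded Hankel matrix on $\ell_2$ is a
corner of a multiplier.  B\"ottcher and Silbermann raise the $\ell_p$ version as
an open problem in \cite[Chapter~2]{BS}.  We show that it is false, even for
compact Hankel operators (Theorem~\ref{nehari}).

\section{Banach spaces}

We begin by fixing notation and recalling the results which we need.  Scalars are
complex, $p'$ is the conjugate index to $p$, and angle brackets denote bilinear
pairings.  We write $\M_n$ for $\mc B(\ell_p^n)$.  If $S$ and $T$ are operators
between $L_p$ spaces, then $\|S\otimes T\|=\|S\|\|T\|$, by Fubini's theorem.  If
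$S$ preserves real functions, then its norm may be computed on real functions,
because $|z|^p$ is a fixed multiple of the mean of $|\mathrm{Re}(e^{it}z)|^p$.

The following is Kwapie\'n's theorem \cite{Kw}; see \cite{Pis1} for the form
with constants.

\begin{theorem}\label{kwapien}
Let $X$ be a Banach space and let $C\geq1$.  Then $X$ is $C$-isomorphic to an
$SQ_p$ space if and only if $\|a\otimes I_X\|\leq C\|a\|$ on $\ell_p^n(X)$ for
all $n$ and all $a\in\M_n$.  In this case $\|T\otimes I_X\|\leq C\|T\|$ for every
operator $T$ on an $L_p$ space.
\end{theorem}

Let $Y$ be a subspace of $\mc B(L_p)$.  As in \cite{Daws}, we norm an $m\times n$
matrix over $Y$ by letting it act from $\ell_p^n(L_p)$ to $\ell_p^m(L_p)$.  In
particular, $S_1,\ldots,S_n\in Y$ have a \emph{row norm} and a \emph{column norm},
which are the norms of
\[ (v_i)\mapsto\sum_i S_iv_i \qquad\text{and}\qquad v\mapsto (S_iv)_i \]
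respectively.  For a linear map $u$ between such spaces, $\|u\|_{pcb}$ is the
supremum of the norms of the maps which apply $u$ entrywise to matrices.

\subsection{Martingales}

Let $E_0,\ldots,E_K$ be the conditional expectations onto an increasing sequence
of $\sigma$-finite $\sigma$-algebras, and let $d_k=E_k-E_{k-1}$.  For $p\geq2$, the
Burkholder-Rosenthal inequality \cite[Theorem~2.12]{HH} states that, for
$u_k\in d_k(L_p)$,
\begin{equation}\label{BR}
\Big\|\sum_k u_k\Big\|_p \approx
\Big\|\Big(\sum_k E_{k-1}|u_k|^2\Big)^{1/2}\Big\|_p
+\Big(\sum_k\|u_k\|_p^p\Big)^{1/p},
\end{equation}
with constants depending only on $p$.  The $\sigma$-finite case follows from the
finite case by localising to sets in the smallest $\sigma$-algebra.

\begin{lemma}\label{transform}
With notation as above, let $T_k$ be an operator on $d_k(L_p)$ with
$\|T_ku\|_p\leq\|u\|_p$ and $E_{k-1}|T_ku|^2\leq E_{k-1}|u|^2$ for each $u$.
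Then $\|\sum_k T_kd_k\|\leq C_p$, a constant depending only on $p$.
\end{lemma}
\begin{proof}
Passing from $(d_kf)$ to $(T_kd_kf)$ increases neither term on the right of
(\ref{BR}), and $\|\sum_k d_kf\|_p\leq2\|f\|_p$.
\end{proof}

We also need a classical form of the central limit theorem, for which we
include Lindeberg's proof.  Let $c_p\geq1$ be the $L_p$ norm of a standard real
Gaussian variable, where $p>2$.

\begin{lemma}\label{clt}
Let $p>2$.  There is a function $\omega$, with $\omega(\beta)\to0$ as
$\beta\to0$, which has the following property.  If $X_1,\ldots,X_m$ are
independent real variables of mean zero, with $\sigma^2=\sum_t\E X_t^2\leq1$ and
$\sum_t\E|X_t|^p\leq\beta\leq1$, then
$\big|\E|\sum_tX_t|^p-c_p^p\sigma^p\big|\leq\omega(\beta)$.
\end{lemma}
\begin{proof}
The function $\psi(x)=|x|^p$ is $C^2$ and homogeneous.  So for each $\eta>0$ there
is $C_\eta$ with
\[ \big|\psi(x+h)-\psi(x)-\psi'(x)h-\tfrac12\psi''(x)h^2\big|
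\leq\eta|x|^{p-2}h^2+C_\eta|h|^p \qquad (x,h\in\mathbb R). \]
Replace the $X_t$, one at a time, by independent centred Gaussians $Z_t$ with the
same variances.  We have $\E|Z_t|^p\leq c_p^p\E|X_t|^p$, so by (\ref{BR}) all the
mixed sums which arise have $L_p$ norm at most a constant $C$ depending on $p$.
At each replacement the Taylor terms have equal expectations.  The total change
is therefore at most $2\eta C^{p-2}+C_\eta(1+c_p^p)\beta$.  Take the infimum over
$\eta$.
\end{proof}

\section{Multipliers}

From now on, all groups are locally compact and abelian, and are written
additively.  For a finite measure $\mu$ on $G$, let $\lambda(\mu)\in PM_p(G)$ be
convolution by $\mu$, and write $\lambda(t)$ for $\lambda(\delta_t)$.  Recall that a
multiplier has the same norm on $L_p(G)$ and on $L_{p'}(G)$, and that this norm
dominates its norm on $L_2(G)$.  If $m$ is an invariant mean on $G$, then
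\begin{equation}\label{mean}
\ip{g}{\mc Q(T)f}=m\big(t\mapsto\ip{\lambda(t)g}{T\lambda(t)f}\big)
\qquad (f\in L_p(G),\ g\in L_{p'}(G))
\end{equation}
defines a contractive projection $\mc Q$ of $\mc B(L_p(G))$ onto $PM_p(G)$;
compare \cite[Section~7]{Daws}.

The next lemma is the transference principle of Coifman and Weiss \cite{CW},
stated for matrices.

\begin{lemma}\label{transfer}
Let $G_0$ be discrete, let $\psi:G_0\to G$ be a homomorphism, and let
$\mu=(\mu_{ij})$ be a rectangular matrix of finitely supported measures on $G_0$.
Then $\|(\lambda(\psi_*\mu_{ij}))\|\leq\|(\lambda(\mu_{ij}))\|$.
\end{lemma}
\begin{proof}
Let the finite set $K$ contain the supports, and let $F\subseteq G_0$ be finite.
Given $u\in\ell_p^n(L_p(G))$, set $U(h)=u(\,\cdot+\psi(h))$ for $h\in F-K$, and
$U(h)=0$ otherwise.  For $h\in F$, the function $(\mu*U)(h)$ is a translate of
$\psi_*\mu*u$.  Hence
$|F|\,\|\psi_*\mu*u\|^p\leq|F-K|\,\|(\lambda(\mu_{ij}))\|^p\|u\|^p$.
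Now let $F$ run through a F{\o}lner net.
\end{proof}

\begin{lemma}\label{structure}
An infinite group $G$ either has a discrete subgroup isomorphic to $\Z$, or has a
strictly monotone sequence of compact subgroups in which the index between any
two consecutive terms is finite.
\end{lemma}
\begin{proof}
Suppose that there is no discrete copy of $\Z$.  By the structure theorem
\cite[Theorem~24.30]{HR}, $G$ has a compact open subgroup $K$, and then $G/K$ is a
torsion group.  If $G/K$ is infinite, pull back a strictly increasing sequence of
finite subgroups.  Otherwise $G$ is compact.  If $\hat G$ is a torsion group, take
the annihilators of a strictly increasing sequence of finite subgroups of
$\hat G$.  If not, then some character maps $G$ onto the circle, and we pull back
the groups of $2^k$th roots of unity.
\end{proof}

\section{Rows and columns}

Throughout this section $p>2$ and $\gamma=1/2-1/p$.  We fix a prime $r$, and call
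a group \emph{elementary} if it is a finite power of $\Z_r=\Z/r\Z$.  Rescaling
Haar measure does not change the norms of matrices of multipliers, so we shall use
counting measure or probability measure as is convenient.

\subsection{Columns}

Correlation with a random sequence of signs takes that sequence to a point mass.
The point of the next lemma is that, when $p>2$, one input cannot serve several
such correlations at once.

\begin{lemma}\label{signs}
Fix $n$, and let $\alpha=\gamma/10$.  Let $\Gamma$ be an elementary group of large
order $N$, with counting measure.  There are functions
$b_1,\ldots,b_n:\Gamma\to\{\pm1\}$ such that the multipliers
\[ (H_jv)(x)=N^{-1/p'}\sum_y b_j(y-x)v(y) \qquad (x\in\Gamma) \]
have the following properties:
\begin{enumerate}
\item $|\sum_yb_j(y)|\leq N^{1/2+\alpha}$, and $H_j$ has norm at most
$N^{\alpha-\gamma}$ on $\ell_2(\Gamma)$;
\item the unit vector $u_j=N^{-1/p}b_j$ satisfies $(H_ju_j)(0)=1$ and
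$\|H_ju_j-\delta_0\|_p\leq N^{\alpha-\gamma}$;
\item the column norm of $(H_j)$ is at most $1+o(1)$ as $N\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose all the signs independently at random.  Consider the real and imaginary
parts of the sums $\sum_yb_j(y)\chi(y)$, for $\chi\in\hat\Gamma$, and the sums
$\sum_yb_i(y-x)b_j(y)$, for $(i,x)\not=(j,0)$.  Each has mean zero, depends on at
most $2N$ signs, and changes by at most $4$ when one sign is changed.  By the
bounded differences inequality \cite{McD}, each exceeds $t$ in modulus with
probability at most $2\exp(-t^2/16N)$.  There are $O(n^2N)$ of them.  So for large
$N$ we may choose the signs so that all these sums have modulus at most
$N^{1/2+\alpha}$.  This gives (1) and (2).

For (3), let $\|v\|_p\leq1$, so that $\|N^{-\gamma}v\|_2\leq1$.  Set
$z_{j,x}=(H_jv)(x)$.  By (1), $\|z\|_2^2\leq nN^{2\alpha}$.  Let
$\Omega=\{(j,x):|z_{j,x}|>N^{-1/8}\}$.  Then $|\Omega|\leq nN^{2\alpha+1/4}$, and
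\[ \sum_{\Omega^c}|z_{j,x}|^p\leq nN^{2\alpha-(p-2)/8}\longrightarrow0. \]
Now $z_{j,x}$ is the inner product of $N^{-\gamma}v$ with the unit vector
$N^{-1/2}b_j(\cdot-x)$ of $\ell_2(\Gamma)$.  Two such vectors, with different
indices, have inner product at most $N^{\alpha-1/2}$ in modulus.  So the Gram
matrix of those indexed by $\Omega$ has norm at most $1+nN^{3\alpha-1/4}=1+o(1)$.
Hence $\sum_\Omega|z_{j,x}|^p\leq(\sum_\Omega|z_{j,x}|^2)^{p/2}\leq1+o(1)$, as
required.
\end{proof}

\begin{proposition}\label{column}
Let $n\in\mathbb N$ and $\epsilon>0$.  On some elementary group there are
multipliers $C_1,\ldots,C_n$ of column norm at most $1+\epsilon$, disjointly
supported unit vectors $f_1,\ldots,f_n\in L_p$, and a unit vector $e\in L_{p'}$,
such that $\ip{e}{C_jf_l}=\delta_{jl}$.
\end{proposition}
\begin{proof}
Choose distinct points $t_1,\ldots,t_n\in\Gamma$.  On $\Gamma\times\Gamma$, take
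$C_j=H_j\otimes\lambda(-t_j)$, $f_l=u_l\otimes\delta_{t_l}$ and
$e=\delta_0\otimes\delta_0$.  The translations do not affect the column norm.
\end{proof}

\subsection{Rows}

Rows are harder.  Taking adjoints above gives a row on $L_{p'}$, not on $L_p$.
We need multipliers which are all nearly norm-attaining at one common input, but
whose outputs cannot reinforce each other.  We start with two operators, and allow
their input to have several components.  They correspond to the two terms in
Rosenthal's inequality \cite{Ros} for sums of independent variables: one operator
has a Gaussian output, while the output of the other lives on rare events.

\begin{lemma}\label{two}
Let $\epsilon>0$.  There are $m\in\mathbb N$, an elementary group $G$, two rows of
multipliers $A,B:\ell_p^m(L_p(G))\to L_p(G)$, and a unit vector
$x\in\ell_p^m(L_p(G))$, such that $\|Ax\|\geq1-\epsilon$, $\|Bx\|\geq1-\epsilon$
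and
\[ \|Av+Bw\|\leq(1+\epsilon)\big(\|v\|^p+\|w\|^p\big)^{1/p}
\qquad (v,w\in\ell_p^m(L_p(G))). \]
\end{lemma}
\begin{proof}
Take $b=b_1$ and $H=H_1$ from Lemma~\ref{signs}, with $n=1$, and put
$\eta=N^{\alpha-\gamma}$.  Let $G=\Gamma^m$, with probability measure.  We shall
choose $m$ first and then let $N\to\infty$; the notation $o(1)$ refers to this last
limit.  Let $P_t$ be the conditional expectation onto the functions of the $t$th
coordinate, and let $H^{(t)}$ be $H$ acting in that coordinate.  These are
multipliers, as is the expectation $\E$.  Define
\[ A_t=c_p^{-1}m^{-\gamma}(P_t-\E),\qquad B_t=H^{(t)}P_t,\qquad
x_t(y)=m^{-1/p}b(y_t) \qquad (1\leq t\leq m). \]

Let $v$ be real with $\|v\|\leq1$.  The variables $c_pA_tv_t$ are independent and
have mean zero.  Their variances sum to at most
$m^{-2\gamma}\sum_t\|v_t\|_p^2\leq1$, and their $p$th moments sum to at most
$2^pm^{-p\gamma}$.  When $v=x$, the variances sum to $1-(\E b)^2=1-o(1)$.  By
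Lemma~\ref{clt}, we may therefore fix $m$ so large that
\[ \|A\|\leq1+\epsilon/3,\qquad \|Ax\|\geq1-\epsilon/2-o(1),\qquad
2m^{-\gamma}\leq\epsilon/3. \]
By Lemma~\ref{signs}(2), $Bx$ is within $o(1)$ of
$m^{-1/p}\sum_tN^{1/p}1_{\{y_t=0\}}$.  This is a sum of $m$ non-negative functions,
each of norm $m^{-1/p}$, so it has norm at least $1$.  Thus $\|Bx\|\geq1-o(1)$.

Now let $\|v\|^p+\|w\|^p\leq1$, and set $X_t=A_tv_t$, $Y_t=B_tw_t$ and
$Z=Av+Bw$.  Both $X_t$ and $Y_t$ depend only on the $t$th coordinate, and
\[ \|X_t\|_p\leq2m^{-\gamma}\|v_t\|_p,\qquad
\|Y_t\|_p\leq(1+o(1))\|w_t\|_p,\qquad \|Y_t\|_2\leq\eta. \]
The set $\Omega_t=\{|Y_t|>1\}$ has measure at most $\eta^2$, and
$\|1_{\Omega_t^c}Y_t\|_p\leq\eta^{2/p}$.  So if $\Omega=\bigcup_t\Omega_t$, then
\[ \|1_{\Omega^c}Z\|_p\leq\|Av\|_p+o(1). \]
For $s\not=t$, independence gives
$\|1_{\Omega_t}(X_s+Y_s)\|_p\leq\eta^{2/p}\|X_s+Y_s\|_p=o(1)$, and so
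\[ \|1_{\Omega_t}Z\|_p\leq\|Y_t\|_p+\|X_t\|_p+o(1). \]
The $m+1$ sets $\Omega^c,\Omega_1,\ldots,\Omega_m$ cover $G$.  By the triangle
inequality in $\ell_p^{m+1}$,
\[ \|Z\|_p\leq\Big(\|Av\|_p^p+\sum_t\|Y_t\|_p^p\Big)^{1/p}+2m^{-\gamma}+o(1)
\leq1+2\epsilon/3+o(1). \]
All the error terms are uniform in $v$ and $w$, which completes the proof.
\end{proof}

Because the constant is close to $1$, we can take tensor powers.  We can then use
a column to remove the extra components of the input.

\begin{proposition}\label{row}
Let $n\in\mathbb N$ and $\epsilon>0$.  On some elementary group there are
multipliers $R_1,\ldots,R_n$ of row norm at most $1+\epsilon$, a unit vector
$f\in L_p$, and disjointly supported unit vectors $g_1,\ldots,g_n\in L_{p'}$, such
that $\ip{g_k}{R_if}=\delta_{ik}$.
\end{proposition}
\begin{proof}
We may suppose that $n=2^d$.  Apply Lemma~\ref{two} with a small $\epsilon'>0$.
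Let $D_1,\ldots,D_n$ be the $d$-fold tensor products whose factors are each $A$ or
$B$.  Each $D_i$ is a row $(D_{i,t})$ of multipliers on $G_1=G^d$, indexed by
$t\in\{1,\ldots,m\}^d$.  The whole row $(D_{i,t})_{i,t}$ is the $d$th tensor power
of $(A\ \ B)$, and so has norm at most $(1+\epsilon')^d$.  The unit vector
$y=x^{\otimes d}$ satisfies $\|D_iy\|\geq(1-\epsilon')^d$.  Choose unit vectors
$h_i\in L_{p'}(G_1)$ with $\ip{h_i}{D_iy}=\|D_iy\|$.

Let $(C_t)$, $(f_t)$ and $e$ be given by Proposition~\ref{column}, for $m^d$ and
$\epsilon'$, on a group $G_2$.  Let $s_1,\ldots,s_n$ be distinct points of an
elementary group $G_3$, with counting measure.  On $G_1\times G_2\times G_3$, put
\begin{gather*}
R_i=\|D_iy\|^{-1}\sum_tD_{i,t}\otimes C_t\otimes\lambda(s_i),\\
f=\sum_ty_t\otimes f_t\otimes\delta_0,\qquad g_k=h_k\otimes e\otimes\delta_{s_k}.
\end{gather*}
As the $f_t$ are disjointly supported, $\|f\|_p=1$.  Direct substitution gives
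$\ip{g_k}{R_if}=\delta_{ik}$.  To compute $\sum_iR_iv_i$, we translate and rescale
each $v_i$, apply the column $(C_t)$ to each, and then apply the row $(D_{i,t})$.
So the row norm of $(R_i)$ is at most $(1+\epsilon')^{d+1}(1-\epsilon')^{-d}$,
which is at most $1+\epsilon$ when $\epsilon'$ is small.
\end{proof}

\section{Matrix algebras}

We now allow any $p\not=2$.  The following definition records what we shall carry
from one group to another.

\begin{definition}
An \emph{$(n,\epsilon)$-system} on $G$ consists of finite measures $\rho_i$ and
$\kappa_j$, disjointly supported unit vectors $f_l\in L_p(G)$, and disjointly
supported unit vectors $g_k\in L_{p'}(G)$, for $1\leq i,j,k,l\leq n$, such that:
\begin{enumerate}
\item the row $R=(\lambda(\rho_i))$ and the column $C=(\lambda(\kappa_j))$ have
norm at most $1+\epsilon$;
\item $|\ip{g_k}{\rho_i*\kappa_j*f_l}-\delta_{ik}\delta_{jl}|\leq\epsilon$ for all
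$i,j,k,l$.
\end{enumerate}
\end{definition}

Given such a system, define $\phi:\M_n\to PM_p(G)$ and $\theta:PM_p(G)\to\M_n$ by
\[ \phi(a)=\sum_{i,j}a_{ij}\lambda(\rho_i*\kappa_j)=R(a\otimes I)C,
\qquad \theta(T)=\big(\ip{g_k}{Tf_l}\big)_{k,l}=VTU. \]
Here $U:\ell_p^n\to L_p(G)$ sends $\delta_l$ to $f_l$, and $Vv=(\ip{g_k}{v})_k$.
By disjointness of supports and H\"older's inequality, $U\otimes I_X$ and
$V\otimes I_X$ are contractions for \emph{every} Banach space $X$.  By (2),
$\theta\phi-\mathrm{id}$ is a combination of the $n^4$ maps
$a\mapsto a_{ij}e_{kl}$, with coefficients of modulus at most $\epsilon$.  Hence
\begin{equation}\label{est}
\|\phi\|_{pcb}\leq(1+\epsilon)^2,\qquad \|\theta\|_{pcb}\leq1,\qquad
\|\theta\phi-\mathrm{id}\|_{pcb}\leq n^4\epsilon,
\end{equation}
and likewise $\|(\theta\phi(a)-a)\otimes I_X\|\leq n^4\epsilon\|a\|$ for every $X$.

\begin{proposition}\label{discrete}
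Let $p\not=2$, $n\in\mathbb N$ and $\epsilon>0$.  There is $s\in\mathbb N$ such that
$\Z$, and every finite abelian group of sufficiently large order, carries an
$(n,\epsilon)$-system in which each measure and each vector is supported on at
most $s$ points.
\end{proposition}
\begin{proof}
Taking adjoints turns a system for $p$ into a system for $p'$: we reflect the
measures, interchange the $\rho_i$ with the $\kappa_j$, and interchange the $f_l$
with the $g_k$.  So suppose that $p>2$.  For each prime $r$, take the product of the
groups in Propositions~\ref{row} and~\ref{column}.  The multipliers $R_i\otimes I$
and $I\otimes C_j$, with the vectors $f\otimes f_l$ and $g_k\otimes e$, form an
$(n,\epsilon)$-system on some group $\Z_r^d$, with no error in (2).

We next lift the system on $\Z_2^d$ to $\Z^d$.  For $S\subseteq\{1,\ldots,d\}$,
replace the point mass at $1_S\in\Z_2^d$ by the convolution product of the
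measures $(\delta_{e_t}+\delta_{-e_t})/2$, for $t\in S$.  Extending linearly gives
a map $\mu\mapsto\tilde\mu$, and $\tilde\mu$ pushes forward to $\mu$ under reduction
modulo $2$.  On $\ell_p(\Z)$, convolution by $(\delta_1+\delta_{-1})/2$ is the
average of two involutions, one exchanging each $2x$ with $2x+1$, and the other
exchanging each $2x$ with $2x-1$.  Choosing one of these in each coordinate gives
a free action of $\Z_2^d$ on $\Z^d$.  So $\lambda(\tilde\mu)$ is the average of the
images of $\mu$ under $2^d$ representations, each of which is an $\ell_p$-sum of
copies of the regular representation.  Thus lifting does not increase row or
column norms.  Extend the $f_l$ and $g_k$ periodically, restrict them to
$[0,2L)^d$, and normalise.  As $L\to\infty$, the pairings in (2) converge to their
values on $\Z_2^d$.  This gives a finitely supported $(n,\epsilon)$-system on
$\Z^d$.

For large $B$, the homomorphism $x\mapsto\sum_tx_tB^{t-1}$ from $\Z^d$ to $\Z$ is
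injective on the union of the supports of all the $f_l$, $g_k$ and
$\rho_i*\kappa_j*f_l$.  The same is true after reduction modulo $M$, for all $M$
at least some $M_0$.  Pushing forward preserves (2), and Lemma~\ref{transfer}
preserves (1).  So we have systems on $\Z$ and on these groups $\Z_M$.

Finally, consider a large finite abelian group.  Either it contains some $\Z_M$
with $M\geq M_0$, or it is a product of many cyclic groups of prime power order
less than $M_0$.  In the second case it contains a large power of $\Z_r$, for some
prime $r<M_0$.  By Lemma~\ref{transfer}, a system on a subgroup is a system on the
whole group.  Only finitely many different systems have been pushed forward, so
the sizes of the supports are bounded.
\end{proof}

\begin{lemma}\label{induce}
Let $K$ be a compact subgroup of $G$, and let $G_0$ be a discrete subgroup of
$G/K$.  A finitely supported $(n,\epsilon)$-system on $G_0$ induces an
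$(n,\epsilon)$-system on $G$, with the same pairings in (2).
\end{lemma}
\begin{proof}
Choose a compact neighbourhood $O$ of $0$ in $G/K$ whose translates by $G_0$ are
disjoint.  Replace $f_l$ by $|O|^{-1/p}\sum_{h\in G_0}f_l(h)1_{O+h}$, and treat
$g_k$ similarly, with $p'$.  By Lemma~\ref{transfer}, this gives a system on $G/K$.
Now pull the vectors back to $G$, and replace each point mass by the Haar
probability measure of the corresponding coset of $K$.  Each new multiplier first
averages over $K$, which is a contraction, and then applies the old multiplier.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be an infinite locally compact abelian group, and let $1<p<\infty$ with
$p\not=2$.  For all $n\in\mathbb N$ and $\epsilon>0$, $G$ carries an
$(n,\epsilon)$-system.  Consequently, for all $n$ and $\epsilon$, there are linear
maps $\phi:\M_n\to PM_p(G)$ and $\theta:PM_p(G)\to\M_n$ with
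$\theta\phi=\mathrm{id}$ and $\|\phi\|_{pcb}\|\theta\|_{pcb}\leq1+\epsilon$.
\end{theorem}
\begin{proof}
By Lemma~\ref{structure}, either $G$ has a discrete copy of $\Z$, or quotients of
$G$ by compact subgroups have arbitrarily large finite subgroups.  Now apply
Proposition~\ref{discrete} and Lemma~\ref{induce}.  For the last claim, use
(\ref{est}) with a much smaller $\epsilon$, and replace $\theta$ by
$(\theta\phi)^{-1}\theta$.
\end{proof}

\section{Vector-valued multipliers}

We can now solve the problem stated in the introduction.  What matters is that
$\theta$ is implemented by operators $U$ and $V$ which extend contractively to every
Banach space.

\begin{theorem}\label{vector}
Let $G$ be an infinite locally compact abelian group, let $1<p<\infty$ with
$p\not=2$, and let $X$ be a Banach space.  Then the following are equivalent:
\begin{enumerate}
\item $T\otimes I_X$ is bounded on $L_p(G,X)$ for every $T\in PM_p(G)$;
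\item $X$ is isomorphic to an $SQ_p$ space.
\end{enumerate}
Furthermore, for $C\geq1$, we have $\|T\otimes I_X\|\leq C\|T\|$ for all
$T\in PM_p(G)$ if and only if $X$ is $C$-isomorphic to an $SQ_p$ space.
\end{theorem}
\begin{proof}
If (1) holds, then $T\mapsto T\otimes I_X$ has closed graph, and so is bounded.  It
therefore suffices to prove the last statement, one direction of which is in
Theorem~\ref{kwapien}.  Suppose that $\|T\otimes I_X\|\leq C\|T\|$ for all
multipliers $T$.  Let $a\in\M_n$, and take an $(n,\epsilon)$-system on $G$.  Then
\begin{align*}
\|a\otimes I_X\|&\leq\|(V\otimes I_X)(\phi(a)\otimes I_X)(U\otimes I_X)\|
+n^4\epsilon\|a\| \\
&\leq\big(C(1+\epsilon)^2+n^4\epsilon\big)\|a\|.
\end{align*}
Let $\epsilon\to0$, and apply Theorem~\ref{kwapien}.
\end{proof}

In particular, the answer and the best constant do not depend on the group.  Taking
$C=1$ gives an isometric characterisation of $SQ_p$ spaces by multipliers on
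$\Z$, on the circle, or on the real line.

\section{The Banach space of multipliers}

Fix a sequence $(n_k)$ in which every positive integer occurs infinitely often, and
let $W$ be the $\ell_\infty$-sum of the spaces $\M_{n_k}$.  Then $W$ is isometric to
$\ell_\infty(W)$.  We shall combine our copies of the $\M_{n_k}$ into one copy of
$W$, by letting each act on its own martingale difference.

\begin{proposition}\label{complemented}
Let $G$ be infinite and second countable, and let $p>2$.  Then $W$ is isomorphic to
a complemented subspace of $PM_p(G)$.
\end{proposition}
\begin{proof}
Let $\epsilon_k=1/(8n_k^4)$.  We shall choose an $(n_k,\epsilon_k)$-system for each
$k$; let $\phi_k$ be the associated map, so that $\|\phi_k\|\leq2$.  We shall also
construct a bounded linear map $\Phi:W\to PM_p(G)$ and contractions
$\theta_k:PM_p(G)\to\M_{n_k}$ with the following property.  Whenever
$a=(a_k)$ has $\|a\|\leq1$,
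\begin{equation}\label{goal}
\big|(\theta_k\Phi(a))_{ij}-\ip{g_i}{\phi_k(a_k)f_j}\big|\leq\epsilon_k
\qquad (1\leq i,j\leq n_k),
\end{equation}
where $f_j$ and $g_i$ belong to the $k$th system.  With (\ref{est}), this gives
$\|\theta_k\Phi(a)-a_k\|\leq1/4$.  So $a\mapsto(\theta_k\Phi(a))_k$ is invertible on
$W$, and the result follows.  We consider the two cases of Lemma~\ref{structure}.

Suppose first that $G$ has a monotone sequence of compact subgroups as in that
lemma.  Pass to a subsequence, so that the $k$th consecutive pair
$K_k'\subseteq K_k$ has very large index $N_k$.  Take the $k$th system on
$K_k/K_k'$, with supports of size at most $s_k$, where $s_k$ does not depend on $N_k$.
Induce it to $G$, and let $\theta_k$ be the associated map.  Let $E_k'$ and $E_k$ be
the averaging operators over $K_k'$ and $K_k$, and set $d_k=E_k'-E_k$ and
$T_k=\phi_k(a_k)$.

On each coset of $K_k$, the operator $T_k$ acts on $K_k'$-invariant functions by a
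convolution on $K_k/K_k'$.  This convolution has norm at most $2$ on $\ell_p$, and
hence on $\ell_2$.  By Lemma~\ref{transform}, the partial sums of $\sum_kT_kd_k$
have norm at most $2C_p$; if the subgroups increase, we list the terms in reverse
order to apply the lemma.  Let $\Phi(a)$ be the weak operator limit of the partial
sums along a fixed free ultrafilter.  Then $\Phi(a)\in PM_p(G)$ and
$\Phi(a)d_k=T_kd_k$.  Each vector $f_j$ of the $k$th system is $K_k'$-invariant, and
within any coset of $K_k$ it is supported on at most $s_k$ cosets of $K_k'$.  So
$f_j=d_kf_j+E_kf_j$ and $\|E_kf_j\|_p\leq(s_k/N_k)^{1/p'}$.  Hence
\[ \|(\Phi(a)-T_k)f_j\|_p\leq(2C_p+2)(s_k/N_k)^{1/p'}, \]
which gives (\ref{goal}) if $N_k$ is large enough.

Next suppose that $G=\Z$.  Take finitely supported systems on $\Z$, and let $\mu_k$
be the measure with $\lambda(\mu_k)=\phi_k(a_k)$.  We choose integers $q_k$ and $N_k$
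inductively, and put $M_0=1$ and $M_k=N_kM_{k-1}$.  Let $E_k$ be the conditional
expectation for the partition of $\Z$ into the intervals $[tM_k,(t+1)M_k)$, and let
$d_k=E_{k-1}-E_k$.  On each of these intervals, identify the range of $E_{k-1}$ with
the functions on $\Z_{N_k}$.  Let $T_k$ act there as convolution by the image of
$\mu_k$ under $t\mapsto q_kt \bmod N_k$.  By Lemmas~\ref{transfer}
and~\ref{transform}, we may form $\Psi(a)=\sum_kT_kd_k$ as before.  It has norm at
most $2C_p$, whatever the choices of $q_k$ and $N_k$.  Set $\Phi(a)=\mc Q(\Psi(a))$,
where $\mc Q$ is as in (\ref{mean}).

Fix $k$, let $D=q_kM_{k-1}$, and let $\nu$ be the image of $\mu_k$ under
$t\mapsto Dt$, so that $\|\lambda(\nu)\|\leq2$.  Define
\[ F_j=D^{-1/p}\sum_tf_j(t)1_{[tD,(t+1)D)},\qquad
G_i=D^{-1/p'}\sum_tg_i(t)1_{[tD,(t+1)D)}. \]
Then $\ip{G_i}{\nu*F_j}=\ip{g_i}{\mu_k*f_j}$, and
$\theta_k(T)=(\ip{G_i}{TF_j})_{i,j}$ is a contraction.  Let $F=\lambda(\tau)F_j$ for
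some $\tau\in\Z$.  The function $F$ has a bounded number of jumps, so
$\|E_{k-1}F-F\|_p=O(q_k^{-1/p})$.  For fixed $q_k$, we have $\|E_kF\|_p\to0$ as
$N_k\to\infty$.  Both estimates are uniform in $\tau$.  As $\Psi(a)d_k=T_kd_k$, it
follows that $\Psi(a)F$ is as close as we please to $T_kE_{k-1}F$.

Unless $\tau$ lies within a fixed multiple of $D$ of an endpoint of one of the
intervals of length $M_k$, the cyclic convolution does not wrap around.  Then
$T_kE_{k-1}F=\nu*E_{k-1}F$, which is close to $\nu*F$.  The exceptional $\tau$ form a
periodic set whose density tends to $0$ as $N_k\to\infty$.  Taking the mean over
$\tau$ in (\ref{mean}), we obtain (\ref{goal}) by choosing first $q_k$, and then
$N_k$, sufficiently large.  These estimates do not depend on the later choices.

Finally, suppose that $G$ has a discrete subgroup $\Z$.  Letting a multiplier on
$\ell_p(\Z)$ act on each coset of $\Z$ embeds $PM_p(\Z)$ isometrically in $PM_p(G)$.
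Extend the $F_j$ and $G_i$ to $G$ as in Lemma~\ref{induce}.  The pairings are
unchanged, so (\ref{goal}) still holds.
\end{proof}

Arias and Farmer showed in \cite{AF} that $\mc B(\ell_p)$ is isomorphic to the
$\ell_\infty$-sum of the $\M_n$.  The short argument also applies to $PM_p(G)$, now
that we have Proposition~\ref{complemented}.

\begin{theorem}\label{iso}
Let $G$ be an infinite, second countable, locally compact abelian group, and let
$1<p<\infty$ with $p\not=2$.  Then $PM_p(G)$ is isomorphic, as a Banach space, to
$\mc B(\ell_p)$.  In particular, $PM_p(G)$ does not have the approximation property.
\end{theorem}
\begin{proof}
As $PM_p(G)=PM_{p'}(G)$ and $\mc B(\ell_p)\cong\mc B(\ell_{p'})$, we may suppose that
$p>2$.  A separable $L_p$ space has contractive projections $P_k$ which converge
strongly to the identity, and whose ranges are finite-dimensional $\ell_p$ spaces.
The map $T\mapsto(P_kTP_k)$ has a contractive left inverse, given by the weak
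operator limit along a free ultrafilter.  So $\mc B(L_p)$ is isomorphic to a
complemented subspace of $W$.  By (\ref{mean}), the same is true of $PM_p(G)$.

Conversely, $W$ embeds as a complemented subspace of $PM_p(G)$, by
Proposition~\ref{complemented}, and of $\mc B(\ell_p)$, as the block diagonal
operators.  As $W\cong\ell_\infty(W)$, Pe{\l}czy\'nski's decomposition method shows
that both spaces are isomorphic to $W$.

The Rademacher functions span a complemented copy of $\ell_2$ in $L_p[0,1]$.  So
$\mc B(\ell_2)$ embeds as a complemented subspace of $\mc B(L_p[0,1])$, and hence of
$W$.  By Szankowski's theorem \cite{Sz}, $\mc B(\ell_2)$ fails the approximation
property, and therefore so does $W$.
\end{proof}

\section{Hankel operators}

For a sequence $c=(c_k)_{k\geq1}$, let $\mc H(c)$ be the Hankel matrix
$(c_{i+j+1})_{i,j\geq0}$.  After a reflection, this is the part of convolution by
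$c$ which maps $\ell_p(-\infty,-1]$ to $\ell_p[0,\infty)$.  Call $T\in PM_p(\Z)$ a
\emph{symbol} for $\mc H(c)$ if $(T\delta_0)(k)=c_k$ for all $k\geq1$.  In this case
$\|\mc H(c)\|\leq\|T\|$.  Nehari's theorem says that, when $p=2$, every bounded
Hankel matrix has a symbol.

The counterpart of Nehari's theorem for finite matrices is Arveson's distance
formula \cite{Arv}.  We first show that this fails on $\ell_p^n$ by an unbounded
factor.  The \emph{corners} of $a\in\M_n$ are the submatrices
$(a_{ij})_{i\geq r>j}$.

\begin{lemma}\label{arveson}
Let $p>2$, and set $K_p=2^{1/p}(1-2^{-1/p})^{-1}$.  For each $J\in\mathbb N$ there is
a strictly lower triangular matrix $a$, with entries in $[0,1]$, such that every
corner of $a$ has norm at most $K_p$, while every matrix $b$ which agrees with $a$
below the diagonal has $\|b\|\geq J^{1/2-1/p}/2$.
\end{lemma}
\begin{proof}
Our index set is $\{0,\ldots,2^J-1\}\times\{1,\ldots,J\}$, ordered
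lexicographically.  Let $I$ range over the dyadic subintervals of
$\{0,\ldots,2^J-1\}$ of length $2^{k(I)}$, where $1\leq k(I)\leq J$.  Write $I_-$ and
$I_+$ for the left and right halves of $I$.  Define
\[ (ax)(w,1)=\sum_{I:\,w\in I_+}\frac1{|I_-|}\sum_{w'\in I_-}x(w',k(I)),
\qquad (ax)(w,k)=0 \quad (k>1). \]

Consider the corner at $r=(w_0,k_0)$.  Only the intervals
$I_1\subseteq\cdots\subseteq I_J$ which contain $w_0$ contribute to it.  Put
$t_k=\|x(\cdot,k)\|_p$.  The image of $x$ under the corner is dominated pointwise by
$\sum_k2^{-(k-1)/p}t_k1_{I_k}$.  Splitting this function over $I_1$ and the sets
$I_l\setminus I_{l-1}$, we see that its norm is at most
\[ 2^{1/p}\Big(\sum_l\Big(\sum_{k\geq l}2^{-(k-l)/p}t_k\Big)^p\Big)^{1/p}
\leq K_p\|x\|_p. \]

Now let $b$ agree with $a$ below the diagonal.  Take independent random signs
$\sigma_I$, and set
\[ x=\sum_I\sigma_I1_{I_-}\otimes\delta_{k(I)},\qquad
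y=\sum_I\sigma_I1_{I_+}\otimes\delta_1. \]
The expectation of $\ip{y}{bx}$ involves only entries below the diagonal, and
equals $\sum_I|I_+|=J2^{J-1}$.  On the other hand, $\|x\|_p\leq(J2^J)^{1/p}$.  Each
value of $y$ is a sum of at most $J$ independent signs, and $p'<2$, so
$\E\|y\|_{p'}\leq J^{1/2}2^{J/p'}$.  The bound on $\|b\|$ follows.
\end{proof}

\begin{theorem}\label{nehari}
Let $1<p<\infty$ with $p\not=2$.  There is a compact Hankel operator on $\ell_p$
which has no symbol in $PM_p(\Z)$.
\end{theorem}
\begin{proof}
Hankel matrices are symmetric and $PM_p(\Z)=PM_{p'}(\Z)$, so we may suppose that
$p>2$.  Let $a\in\M_n$ be given by Lemma~\ref{arveson}.  Take an
$(n,\epsilon)$-system on $\Z$, with $\epsilon=n^{-3}$, in which everything is
supported in $[-L,L]$.  Let $M>4L$, and put
\[ c=\sum_{i>j}a_{ij}\,\rho_i*\kappa_j*\delta_{(i-j)M}. \]
This is supported on a finite set of positive integers.  We have
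$\lambda(c)=R'(a\otimes I)C'$, where $R'_i=\lambda(\rho_i*\delta_{iM})$ and
$C'_j=\lambda(\kappa_j*\delta_{-jM})$.  The row $R'$ and the column $C'$ each have
norm at most $2$.

Let $v$ be supported on the negative integers.  Then $(C'_jv)(s)=0$ unless
$s<L-jM$.  Also, the restriction of $R'_iu$ to $[0,\infty)$ depends only on the
values $u(s)$ with $s\geq-L-iM$.  Given $s$, let $r$ be the least integer with
$s\geq-L-rM$.  At the point $s$, only the entries $a_{ij}$ with $i\geq r$ and
$j\leq r$ contribute to $\mc H(c)v$.  These entries form the sum of one corner and
one column of the next corner.  Hence $\|\mc H(c)\|\leq8K_p$.

Now let $T$ be any symbol for $\mc H(c)$, and define
$b_{kl}=\ip{\lambda(kM)g_k}{T\lambda(lM)f_l}$.  The translated vectors are
disjointly supported, so $\|b\|\leq\|T\|$.  For $k>l$, the number $b_{kl}$ depends
only on the values of $T\delta_0$ on $(k-l)M+[-2L,2L]$, where $T\delta_0$ agrees
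with $c$.  Thus
\[ b_{kl}=\sum_{i-j=k-l}a_{ij}\ip{g_k}{\rho_i*\kappa_j*f_l}, \]
and so $|b_{kl}-a_{kl}|\leq n\epsilon$.  By Lemma~\ref{arveson},
$\|T\|\geq J^{1/2-1/p}/2-1$.

Let $\mc H_0$ be the norm closure of the finitely supported Hankel matrices.  It
consists of compact Hankel operators.  Suppose that each of them has a symbol.
Choosing a symbol then defines a linear map from $\mc H_0$ to the quotient of
$PM_p(\Z)$ by the symbols of the zero matrix.  This map has closed graph, and so is
bounded.  As $J$ was arbitrary, this contradicts the two estimates above.
\end{proof}

\section{Conclusions}

The $p$-operator space structure of \cite{Daws} was designed for non-abelian
groups, by analogy with the Fourier algebra.  Theorem~\ref{main} shows that, when
$p\not=2$, it is already as complicated as that of the matrix algebras when
$G=\Z$.  The hypothesis $p\not=2$ cannot be dropped from that theorem, nor from
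Theorems~\ref{iso} and~\ref{nehari}, as $PM_2(G)$ is a commutative von Neumann
algebra and Nehari's theorem holds.

Several questions remain.  Theorem~\ref{iso} gives only a Banach space isomorphism,
and we have not shown that it can be made $p$-completely bounded.  We have made no
attempt to estimate how large a finite group must be to carry an
$(n,\epsilon)$-system.  Finally, our rows depend on having many independent
coordinates inside the group.  It would be interesting to know whether
Theorem~\ref{vector} holds for every infinite discrete group, including those whose
abelian subgroups have bounded order.

\end{document}
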